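\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\title{Contact Structures, Branched Surfaces, and Minimal Flows in 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\reals{\mathbb R}
\def\integers{\mathbb Z}
\def\intr{\operatorname{int}}
\def\bdry{\partial}

\begin{document}
\maketitle

\begin{abstract}
We prove that a closed 3-manifold which admits a continuous flow with every orbit dense is aspherical. In particular there is no such flow on the 3-sphere, as conjectured by Gottschalk, on $S^2\times S^1$, or on a nontrivial connected sum. The flow is not assumed to be differentiable or to preserve a volume.

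The proof uses branched surfaces to pass from the flow to contact structures. We show that a minimal flow without a cross-section can be replaced either by a Reeb flow with no unknotted closed orbit, or by a volume preserving flow transverse to both a positive and a negative contact structure. Known theorems on contact structures exclude both possibilities unless the manifold is aspherical.
\end{abstract}

\section{Introduction}\label{Introduction}

Throughout the paper $M$ is a closed connected 3-manifold. It is oriented, except in Theorem \ref{AsphericityThm}.

\begin{defn}
A {\it continuous flow} on $M$ is a continuous action of $\reals$. It is {\it minimal} if every orbit is dense. The manifold is {\it aspherical} if its universal cover is contractible. An {\it unknot} is the boundary of a disc embedded in $M$.
\end{defn}

The classical minimal flows in dimension three are the irrational linear flows on the torus, the nilflows, and the horocycle flows. All of them live on aspherical manifolds. Our main result says that this is necessary.

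\begin{thm}\label{AsphericityThm} {\bf Asphericity Theorem.}
A closed connected 3-manifold which admits a continuous minimal flow is aspherical.
\end{thm}

\begin{corollary}\label{GottschalkCor}
Every continuous flow on $S^3$ has an orbit which is not dense. The same holds for every closed 3-manifold with finite fundamental group, for $S^2\times S^1$, and for every nontrivial connected sum.
\end{corollary}

The first assertion is known as Gottschalk's conjecture, see \cite{Go,Sm} and the account in \cite{FH}. One cannot prove it by looking for a closed orbit, since K.~Kuperberg \cite{Ku} found a smooth nonsingular flow on $S^3$ which has none. Reeb flows do have closed orbits, by Taubes \cite{Ta}, and Fish and Hofer \cite{FH} proved that the flow on a smooth compact regular energy level in $\reals^4$ is never minimal. A proof for continuous vector fields on $S^3$ was announced in the preprint \cite{Vi}. The later paper \cite{FH} treats the conjecture as open, and we make no use of \cite{Vi}.

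Oertel and \'Swi\c atkowski \cite{OS1} proposed to study contact structures through branched surfaces, with the aim of drawing conclusions about the topology of 3-manifolds. Theorem \ref{AsphericityThm} is a conclusion of this kind. We deduce it from the following.

\begin{thm}\label{TrichotomyThm}
Suppose $M$ admits a continuous minimal flow. Then at least one of the following holds:
\begin{enumerate}
\item[(1)] $M$ is a torus bundle over the circle;
\item[(2)] $M$ has a nondegenerate contact form, positive or negative, none of whose closed Reeb orbits is an unknot;
\item[(3)] $M$ has a nowhere vanishing exact 2-form whose kernel is transverse both to a positive and to a negative contact structure.
\end{enumerate}
\end{thm}

Here is an outline of the proof. Cutting a flow along transverse discs gives a branched surface with product complementary pieces. If the flow is altered inside these pieces, its closed orbits are essentially the pseudo-transversal knots of \cite{OS1}. If the flow is minimal and the alteration is small, each closed orbit meets every sector. In Section \ref{Filling} we show that the exterior of such an orbit has a taut foliation, and that the orbit is therefore not an unknot.

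In Section \ref{Alternative} we try to turn the flow into the Reeb flow of a positive contact form. This comes down to finitely many linear inequalities. When they have no solution, the dual inequalities yield an altered flow with a transverse surface bounded negatively by closed orbits. In Section \ref{Transverse} we combine this surface with the taut foliation to obtain a negative contact structure transverse to the flow. Section \ref{Flattening} allows us to keep a transverse negative contact structure while we repeat the argument with the orientation reversed. If both attempts to find a Reeb flow fail, we arrive at (3). Minimality is used only in Section \ref{Smoothing}, where the continuous flow is replaced by a smooth one.

Several of the ideas have earlier sources. The closest is the carrying criterion of \cite{OS2}, in which twisted surfaces of contact are the obstruction to constructing a contamination. Our Proposition \ref{AlternativeProp} is an analogue for Reeb flows, and is in the spirit of Sullivan's duality \cite{Su}. The branched surfaces we use are the flow-spines of Ishii \cite{Is}, and linear inequalities necessary for a flow-spine to be transverse to a Reeb flow appear in \cite{IIKN}. Foliating a neighborhood of the branch locus and extending over punctured sectors is a standard device, compare \cite{Li}.

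By a theorem of Massoni \cite{Mas}, which we do not need, the manifolds in case (3) have taut foliations. We do not know whether this is true of every manifold with a minimal flow.

\section{Boxes and branched surfaces}\label{Boxes}

Until Section \ref{Smoothing}, a {\it flow} is a smooth nowhere zero vector field, considered up to multiplication by positive functions. A surface transverse to a flow $X$ is oriented so that its orientation followed by $X$ is that of $M$. The same rule orients meridians of closed orbits, as boundaries of transverse discs. The flow is {\it exact} if it spans the kernel of a nowhere vanishing exact 2-form $\omega$. We always take $\omega$ positive on transverse surfaces.

\begin{defn}\label{BoxDef}
A {\it box system} for $X$ is a finite disjoint union $Q$ of flow boxes $Q_i=F_i\times[-1,1]$, where $F_i$ is a closed disc and $X=\bdry_t$ on a neighborhood of $Q_i$, such that every orbit meets $\intr Q$. The discs $F_i\times\{t\}$ are the {\it levels}, and $A=\bigcup\bdry F_i\times[-1,1]$ is the {\it side} of $Q$.

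A {\it chord} is an orbit segment with both endpoints on $A$ which is otherwise disjoint from $Q$. The system is {\it generic} if the holonomy along each chord takes the circle $\bdry F_i$ at one end to a curve transverse to the circle $\bdry F_j$ at the other, and no vertical segment of $A$ contains two ends of chords.
\end{defn}

By compactness, all orbit segments of some fixed length meet $\intr Q$. A small perturbation of the circles $\bdry F_i$ makes the system generic, and then there are finitely many chords. In this case $M-\intr Q$ is foliated by compact intervals, and collapsing them gives a branched surface $B$. Its branch locus comes from the intervals which meet $A$, and its double points come from the chords.

Consider the orbit segments which run from the open top of a box to the open bottom of a box and do not otherwise meet $Q$. Their union has finitely many components, one over each sector of $B$. We call these components {\it sectors} too. A {\it pseudo-transversal} is a closed curve which alternately follows $X$ through a sector and climbs through some $\intr F_i\times[-1,1]$, transversely to the levels. Unlike \cite{OS1}, we do not ask that it be embedded or null-homologous.

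\begin{defn}
A {\it modification of $X$ in $Q$} is a flow which equals $X$ outside a compact subset of $\intr Q$, and all of whose orbits in $Q$ run from the bottom to the top. The resulting map from the bottom to the top is its {\it transit map}. The modification is {\it monotone} if it is transverse to the levels.
\end{defn}

After a change of coordinates inside the boxes, $Q$ is a box system for any modification, with the same chords and sectors.

We will use the following 2-forms. Let $p$ be a closed curve which follows $X$ outside a compact subset of $\intr Q$ and climbs through $Q$. Carry a bump 2-form of mass one along $p$, using the flow where $p$ follows it and an isotopy of small discs in the levels elsewhere. This gives a closed 2-form $\omega_p$, supported near $p$ and Poincar\'e dual to it. It is nonnegative on the levels. Outside a compact subset of $\intr Q$ it is annihilated by $X$ and is nonnegative on transverse surfaces. These inequalities are strict along $p$.

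\section{Orbits which meet every sector}\label{Filling}

Let $\gamma$ be a nonempty finite union of closed orbits of $X$. A {\it periodic tube} for $\gamma$ is a neighborhood $N$ consisting of solid tori $D^2\times S^1$ whose circles $\{x\}\times S^1$ are orbits. We write $E=M-\intr N$, and $DE$ for the double of $E$. On each torus of $\bdry E$ we use coordinates $(\theta,z)\in\reals^2/\integers^2$, where $X=\bdry_z$ and the $\theta$-circle is the oriented meridian. Slope means $dz/d\theta$.

\begin{lemma}\label{FoliationLemma}
Let $Q$ be a generic box system for $X$. Suppose $\gamma$ meets every sector and has a sufficiently thin periodic tube, and suppose some meridian is nonzero in $H_1(E)$. Then $E$ has a smooth foliation $\cal F$ transverse to $X$ such that:
\begin{enumerate}
\item[(1)] the induced foliation on each torus of $\bdry E$ has a meridian as a leaf;
\item[(2)] the doubled foliation of $DE$ is taut, and is not the foliation of $S^2\times S^1$ by spheres.
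\end{enumerate}
\end{lemma}

\begin{proof}
Start with the foliation by levels on a neighborhood of $Q$. Let $Z$ be the union of the intervals over the branch locus of $B$. We first extend the foliation to a neighborhood of $Z$. In a thin flow box around the interval over a double point, use a function which increases along $X$ and equals $t$ plus a constant near each place where the interval meets $Q$. The rest of $Z-Q$ consists of vertical rectangles and annuli. Near the boundary of each, the foliation is given by a function which increases along $X$. Composing with diffeomorphisms of $\reals$, we make the functions on the two sides of a rectangle agree near its top and near its bottom. A convex interpolation then extends the foliation.

Write a sector as $s\times I$, and choose $x\in s$ with $\{x\}\times I\subset\gamma$. The foliation is already defined over the complement of a compact connected subsurface $s'$, and we may assume $x\in\intr s'$. There it is a flat connection on the $I$-bundle, trivial near the two ends of $I$. The surface $s'-\{x\}$ is an open regular neighborhood of the union of $\bdry s'$ with some arcs. We extend the flat connection along these arcs, and hence over $s'-\{x\}$. We now have a foliation transverse to $X$ on $M-\gamma$. Let $\cal F$ be its restriction to $E$.

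Each component of a thin tube meets a level of $Q$ in a meridian disc, which gives (1). Every leaf in $M-\gamma$ meets some sector. There it covers $s-\{x\}$, so it enters $N$. Thus every leaf of $\cal F$ meets $\bdry E$, where the orbits are closed transversals. Since $\cal F$ is transverse to $\bdry E$, it can be doubled, and the double is taut. If its leaves were spheres, then by (1) every meridian would be null-homotopic in $DE$, and so in the retract $E$.
\end{proof}

We recall the properties of such foliations which we need.

\begin{fact}\label{TautFact}
Consider a smooth cooriented taut foliation of a closed oriented 3-manifold, other than the foliation of $S^2\times S^1$ by spheres. No closed transversal is null-homotopic {\rm\cite{No}}. The foliation is a $C^0$-limit of tight positive contact structures {\rm\cite{ET}}.
\end{fact}

\begin{lemma}\label{SlopeLemma}
On each torus of $\bdry E$ and for each rational $m\ne0$ there is a simple closed curve of homological slope $m$ transverse to both $X$ and $\cal F$. If $m<0$, its slope is everywhere less than that of $\cal F$.
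\end{lemma}

\begin{proof}
The foliation on the torus has an equation $dz/d\theta=f(\theta,z)$. By (1), its holonomy has translation number $0$. The translation number for $dz/d\theta=f+k$ depends continuously and monotonically on the constant $k$, and tends to $\pm\infty$ with $k$. Choose $k$ for which it equals $m$, and take a closed leaf.
\end{proof}

\begin{corollary}\label{KnottedCor}
A closed orbit which meets every sector of a generic box system is not an unknot.
\end{corollary}

\begin{proof}
Suppose it is. A modification near the orbit makes its return map the identity, so that it has a periodic tube. The meridian is nonzero in $H_1(E)$, so Lemma \ref{FoliationLemma} applies. The longitude which bounds a disc in $E$ is isotopic either to an orbit in $\bdry E$ or to one of the curves of Lemma \ref{SlopeLemma}. This gives a null-homotopic closed transversal, contrary to Fact \ref{TautFact}.
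\end{proof}

\section{Reeb flows and partial sections}\label{Alternative}

\begin{defn}
A {\it positive (negative) partial section} of a flow consists of a nonempty finite union $\gamma$ of closed orbits, a periodic tube for $\gamma$, and a compact surface $S$ properly embedded in $E$ and transverse to the flow, such that every meridian of $\gamma$ has intersection number $+1$ ($-1$) with $S$.
\end{defn}

The surface need not meet every orbit. Reversing the orientation of $M$ exchanges the two signs. This section is devoted to the following alternative.

\begin{proposition}\label{AlternativeProp}
Let $Q$ be a generic box system for an exact flow $X$. Then $X$ has a monotone modification in $Q$ which either is the Reeb flow of a positive contact form, or is exact and has a negative partial section.
\end{proposition}

We begin with a criterion for the existence of a transverse surface. It is a form of Conley's construction of attractors \cite{Co}; see \cite{Mar} for a general theory. Let $\phi_t$ be generated by a vector field $Y$ on $E$ tangent to $\bdry E$. An {\it $(\epsilon,T)$-chain} is a finite sequence of orbit segments, with durations in $[T,2T]$, each followed by a jump of length less than $\epsilon$. For small $\epsilon$, a closed chain has a homology class.

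\begin{lemma}\label{ChainLemma}
Suppose a primitive class $u\in H^1(E;\integers)$ is nonnegative on all closed $(\epsilon,T)$-chains. Then $u$ is dual to a compact properly embedded surface transverse to $Y$.
\end{lemma}

\begin{proof}
Let $\tilde E$ be the infinite cyclic cover determined by $u$, with deck generator $\tau$, and choose a continuous $H:\tilde E\to\reals$ with $H\circ\tau=H+1$. Let $R_0$ consist of $\{H\ge0\}$ and all endpoints of $(\epsilon/2,T)$-chains starting there. The function $H$ is bounded below on $R_0$. Indeed, on a chain which descends far enough, two of the segments start at points whose projections are within $\epsilon/2$, the later point being much lower. The part between them closes up to an $(\epsilon,T)$-chain on which $u<0$.

Let $R$ be the closure of $\bigcup_{t\ge0}\phi_t(R_0)$. It is forward invariant, $H$ is bounded below on it, and $\phi_T(R)\subset\intr R$. Choose a smooth $k:\tilde E\to[0,1]$ with $k^{-1}(1)=\phi_T(R)$ and $k^{-1}(0)=\tilde E-\intr R$, and put
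$$g=\frac1T\int_0^Tk\circ\phi_t\,dt,\qquad\text{so that}\qquad Yg=\frac1T(k\circ\phi_T-k).$$
On $R$ we have $k\circ\phi_T=1$, and off $R$ we have $k=0$. Thus $Yg\ge0$. If $Yg(x)=0$, then either $x\in\phi_T(R)$ and $g(x)=1$, or $\phi_T(x)\notin\intr R$ and $g(x)=0$. Also $g=0$ near the lower end of $\tilde E$ and $g=1$ near the upper end. Hence $f=\sum_n g\circ\tau^n$, with each term read modulo $1$, is a smooth map $E\to\reals/\integers$ representing $u$, and $Yf>0$ wherever $f\ne0$. Take $f^{-1}(1/2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{AlternativeProp}]
Let $\omega$ be the exact form of $X$. Choose polar coordinates $(r,\theta)$, $r\le1$, on each $F_i$ in which $\omega$ is a constant multiple of $r\,dr\wedge d\theta$.

\medskip\noindent
{\bf Step 1. The linear inequalities.}
Let $\Lambda\subset M$ be the directed graph formed by the circles $\bdry F_i\times\{0\}$, directed by $\bdry_\theta$, and by the chords, prolonged along $A$ to level $0$ and directed by $X$. A pseudo-transversal $p$ misses $\Lambda$, so it has an intersection number $p\cdot C$ with every $C\in H_2(M,\Lambda)$. This defines a class $[p]\in H^2(M,\Lambda;\reals)$, which depends only on how often $p$ crosses each sector. In the finite directed graph whose vertices are the boxes and whose edges are the sectors, represent the simple directed cycles by pseudo-transversals $p_1,\dots,p_n$. Every $[p]$ is a nonnegative combination of the $[p_l]$. So is the class $C\mapsto\int_C\omega$, because the fluxes of $\omega$ through the sectors balance at each box.

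By the theorem of the alternative for rational linear inequalities, one of the following holds.
\begin{enumerate}
\item[(a)] There are numbers $x_l\ge0$ and a real 1-cochain $a$ on $\Lambda$, positive on every edge, such that $a(\bdry C)=\sum x_l\,p_l\cdot C$ for all $C\in H_2(M,\Lambda)$.
\item[(b)] There is an integral $C\in H_2(M,\Lambda)$ such that $c=\bdry C$ is a nonzero cycle with nonnegative coefficients, and $p\cdot C\le0$ for every pseudo-transversal $p$.
\end{enumerate}

\noindent
{\bf Step 2. A contact form in case (a).}
Put $\omega_1=\epsilon\omega+\sum x_l\omega_{p_l}$. This form vanishes nowhere, and its kernel $Y_1$ is a monotone modification of $X$. For small $\epsilon>0$, its class in $H^2(M,\Lambda;\reals)$ is the coboundary of a cochain which is still positive on every edge. So $\omega_1$ is exact, and has a primitive $\alpha$ whose integrals over the edges of $\Lambda$ are positive. After adding an exact form, we may assume that $\alpha$ is pointwise positive along the edges, and that $\alpha(X)>0$ at the points of $\bdry F$, where $F=\bigcup F_i\times\{0\}$.

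We next make $\alpha(Y_1)$ positive away from $\intr F$. Every point of $M$ lies on a segment of a $Y_1$-orbit joining consecutive visits to $\intr F$. By genericity such a segment meets $\bdry F$ at most twice, and between two such meetings it is an edge of $\Lambda$. Hence on a thin tube of orbit segments around it, with ends in $\intr F$, there is a function $h_j$ which vanishes near $\bdry F$ and satisfies $(\alpha+dh_j)(Y_1)>0$. Let $\chi_j\ge0$ be a bump function on the tube, constant along the segments. Choose finitely many tubes so that the sets $\{\chi_j>0\}$ cover $M$. The function $h=\sum\chi_jh_j/\sum\chi_j$ is smooth off a compact set $F'\subset\intr F$, vanishes near $\bdry F$, and satisfies $(\alpha+dh)(Y_1)>0$ off $F'$.

Choose $r_0<1$ and a small $\delta>0$ such that $F'\subset\{r<r_0\}$, and such that $h=0$ and $\alpha(\bdry_\theta)>0$ on $\{r_0\le r\le1,\ |t|\le\delta\}$. Cut off $h$ near $F'$ and add its differential to $\alpha$. Now $\alpha\wedge\omega_1>0$ outside the compact set $\{r\le r_0,\ |t|\le\delta/2\}$. Let $\rho(r)$ be nonincreasing, equal to $1$ for $r\le r_0$ and to $0$ near $1$. Let $b(t)\ge0$ be supported in $[-\delta,\delta]$ and positive on $[-\delta/2,\delta/2]$. For $\alpha_K=\alpha+K\rho b\,dt$ we have
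$$\alpha_K\wedge d\alpha_K=\alpha\wedge\omega_1+K\rho b\,dt\wedge\omega_1-K\rho'b\,\alpha(\bdry_\theta)\,dr\wedge d\theta\wedge dt.$$
The last two terms are nonnegative, and the first of them is positive on the compact set above. So $\alpha_K$ is a positive contact form for large $K$. The form $d\alpha_K$ is positive on the levels and equals $\omega_1$ outside a compact subset of $\intr Q$. Its kernel is therefore a monotone modification of $X$.

\medskip\noindent
{\bf Step 3. A flow in case (b).}
Write $c$ as a sum of simple directed cycles $c_j$, with repetitions allowed. If some $c_j$ is a circle $\bdry F_i\times\{0\}$, subtract $F_i\times\{0\}$ from $C$. This preserves the inequalities $p\cdot C\le0$ and strictly decreases $\int_C\omega$, which was already nonpositive. Since $\omega$ is exact, we cannot end with $\bdry C=0$. So we may assume that each $c_j$ contains a chord.

Redraw $c_j$ on $A$ so that it climbs from the end of one chord to the beginning of the next along a {\it strand} $\theta=\theta_\sigma(t)$. We take $\theta_\sigma$ nondecreasing, constant for $t\le0$ and for $t$ near $1$, and with positive derivative on $J=[1/4,1/2]$. Different strands of one $c_j$ are disjoint. By transversality, the chords persist when all the circles $\bdry F_i$ are replaced by the circles of radius $r$ close to $1$. We thus get a family of knots $c_j^r$, with $c_j^1=c_j$, which follow $X$ outside $Q$ and whose strands $\theta=\theta_\sigma(r,t)$ lie at radius $r$ and have the same properties.

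Choose distinct radii $r_j$ close to $1$, and numbers $r',r''$ with $r_j<r'<r''<1$. Then $\gamma_0=\bigcup c_j^{r_j}$ is an embedded link. Let $\Sigma$ be the sum of the annuli swept out by the $c_j^r$ for $r_j\le r\le1$, oriented so that $\bdry\Sigma=c-\gamma_0$. Inside $Q$ these annuli are oriented by $(\bdry_r,\bdry_t)$. So a curve crosses them positively when $\theta-\theta_\sigma(r,t)$ decreases.

Add to $\bdry_t$ a $t$-dependent Hamiltonian vector field on the levels, supported in $\{r<r',\ 0\le t<1\}$, so that $\gamma_0$ becomes a union of closed orbits. The germs of the transit map along the strands can be any area preserving germs, so we can make the return maps the identity. Call this flow $Y_0$, and fix a thin periodic tube for $\gamma_0$. Now put
$$Y=Y_0-k\,\rho(r)b(t)\,\bdry_\theta$$
in every box. Here $k$ is a positive integer, $\rho\ge0$ equals $1$ for $r\le r''$ and $0$ near $r=1$, and $b\ge0$ is supported in $(-1,0)$ with integral $2\pi$. This is a monotone modification of $X$. It is exact, since the changes are Hamiltonian. It has a link $\gamma$ of closed orbits with a periodic tube, obtained from those of $Y_0$ by $k$ negative full twists in each box. Altering $C-\Sigma$ inside the cylinders $\{r\le r',\ t\le0\}$ gives a 2-chain $C_k$ bounded by $\gamma$. Let $u\in H^1(E;\integers)$ be minus the intersection number with $C_k$. It has the value $-1$ on each meridian.

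\medskip\noindent
{\bf Step 4. The partial section.}
Call a curve in $E$ {\it admissible} if it follows $Y$, except that in the layers $\intr F_i\times J$ it may have an additional horizontal velocity of norm less than a small constant $\kappa$. We claim that for small $\kappa$ and large $k$, every closed admissible curve $\beta$ satisfies $\beta\cdot C_k\le0$.

After a small perturbation, $\beta$ is a pseudo-transversal which avoids the orbit segments making up $\Sigma-\intr Q$. Call a passage of $\beta$ through a box {\it inner} if it enters with $r\le r''$, and {\it outer} otherwise. Let $\beta_0$ be obtained by undoing the $k$ full twists on the inner passages. If $n_i$ is the number of strands of $\gamma_0$ in $Q_i$, then
$$\beta\cdot C_k=\beta_0\cdot C-\beta_0\cdot\Sigma-k\sum n_i,$$
where the sum has one term $n_i$ for each inner passage through $Q_i$.

By (b), $\beta_0\cdot C\le0$. For small $\kappa$, an outer passage stays in $\{r>r'\}$, and each function $\theta-\theta_\sigma(r,t)$ is nonincreasing along it. Indeed, outside $J$ the radius is constant and $\dot\theta\le0$, while on $J$ the positive derivative $\bdry_t\theta_\sigma$ dominates the horizontal velocity. So outer passages contribute nonnegatively to $\beta_0\cdot\Sigma$. An inner passage of $\beta_0$ has length bounded independently of $k$, and stays a definite distance from $\gamma_0$ and from $A$. Its contribution to $\beta_0\cdot\Sigma$ is therefore at least $-L$, where $L$ does not depend on $k$ or $\beta$. The contribution is zero if $n_i=0$. The claim follows once $k\ge L$.

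Fix such $\kappa$ and $k$. There are $T$ and compact subsets of the discs $\intr F_i$ such that every orbit segment of duration $T$ crosses a whole layer over one of these subsets. For small $\epsilon$, each step of an $(\epsilon,T)$-chain can then be replaced by a nearby admissible path with the same endpoints, by making the jump during this crossing. So $u\ge0$ on closed $(\epsilon,T)$-chains, and Lemma \ref{ChainLemma} gives a negative partial section.
\end{proof}

\section{Transverse contact structures}\label{Transverse}

\begin{proposition}\label{TransverseProp}
Suppose a flow $Y$ has a positive (negative) partial section whose link $\gamma$ meets every sector of some generic box system. Then $Y$ is transverse to a positive (negative) contact structure on $M$.
\end{proposition}

It suffices to treat the positive case. We need two lemmas about a positive contact structure $\xi$ on $E$ and a properly embedded surface $S$, both transverse to $Y$. In a collar of $S$ where $Y=\bdry_z$, write $\xi=\ker(dz+\lambda_z)$, with $\lambda_z$ a family of 1-forms on $S$. The contact condition reads
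\begin{equation}\label{ContactEq}
d\lambda_z-\lambda_z\wedge\bdry_z\lambda_z>0 .
\end{equation}
The characteristic foliation of $S$ is directed by the vector field dual to $\lambda_0$ under an area form. By (\ref{ContactEq}) it has positive divergence at its zeros, so generically these are sources and saddles.

The first lemma is the elimination lemma of Giroux and Fuchs \cite{Gi,Ge}. We include a proof because the surface must remain transverse to $Y$.

\begin{lemma}\label{EliminationLemma}
Suppose $\xi$ is tight and transverse to $\bdry S$, and no component of $S$ is a disc. Then $S$ can be moved along $Y$, keeping it embedded and fixing its boundary, so that all its singularities are saddles.
\end{lemma}

\begin{proof}
Perturb $S$ so that its characteristic foliation is Morse--Smale, and let $e$ be a source. Some leaf runs from $e$ to a saddle. Otherwise, as there are no sinks, the circle of leaves issuing from $e$ would all approach one side of one closed leaf, or all exit through one boundary circle. That curve would bound a disc in $S$, contrary to the hypotheses. We cancel $e$ against the saddle, and the lemma follows by induction.

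First we make the foliation radial near $e$. Choose coordinates centered at $e$ in which its vector field satisfies $\langle V_0(x),x\rangle\ge c|x|^2$, $c>0$. The Legendrian lifts of the rays from $e$ form a smooth graph $z=w(x)$, with $w=O(|x|^2)$, whose characteristic vector field $V_1$ is a positive multiple of the radial field. For a cutoff $\chi(|x|)$, the field on the graph of $\chi w$ is
$$(1-\chi)V_0+\chi V_1+O(|x|^2|\chi'|)+O(|x|^2).$$
Take $\chi=1$ near $e$, with small support and with $|x||\chi'|$ small. The field then points away from $e$ throughout the support. So no singularity is created, and the separatrix still comes from $e$.

The separatrix now extends slightly past both singularities to a smooth Legendrian arc. Choose oriented coordinates $(s,y)$ on $S$ in which this arc is $\{y=0\}$, with $s$ increasing from the source to the saddle. Write the contact form as $dz+P\,ds+R\,dy$. Along the arc $P=0$, and we put $a(s)=R$ and $b(s)=\bdry_yP$. Then $a<0$ at both ends of the arc, and $a$ vanishes only at the two singularities. There $b<0$, since $-b$ is the eigenvalue transverse to the arc.

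Rescaling $z$ by a function of $s$, we arrange that $\bdry_zP=0$ along the arc. The substitution $y=e^{l(s)}\tilde y$ preserves this and replaces $b$ by $e^l(b+al')$. Taking $l'=-Ka$ with $K$ large, we arrange that $b<0$ on the whole arc. Condition (\ref{ContactEq}) on the arc is now $b-a'<0$.

Choose a smooth function $G$ with $0\le G'\le1$, $G(a)>a$ for all $a$, and $G(a)=0$ for $a\le-\delta$. For small $\delta$, the function $v(s)=-G(a(s))$ vanishes near the ends of the arc. Replace $S$ by the graph
$$z=y\,\chi(y/\epsilon)\,v(s),$$
where $\chi:\reals\to[0,1]$ is supported in $(-1,1)$ and equals $1$ near $0$. On $\{y=0\}$ the induced form has $dy$-coefficient $a+v<0$. Its $ds$-coefficient is
$$y\,\big(b-\chi\,G'(a)\,a'\big)+O(y^2),$$
uniformly in $\epsilon$. The expression in parentheses lies between $b$ and $b-a'$, so it is negative and bounded away from zero. For small $\epsilon$ there is thus no singularity in the strip $|y|\le\epsilon$.
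\end{proof}

\begin{lemma}\label{RotationLemma}
Suppose $\xi$ is transverse to $\bdry S$ and all singularities of $S$ are saddles. Then $\xi$ can be changed in a collar of $S$ to a positive contact structure, still transverse to $Y$, for which $\lambda_0$ is replaced by $-\lambda_0$ near $\bdry S$.
\end{lemma}

\begin{proof}
Near each saddle choose coordinates along the eigendirections, so that
$$\lambda_0=q\,(x\,dy+y\,dx)+p\,(x\,dy-y\,dx)+O(x^2+y^2),\qquad 0<p<q.$$
Give $S$ a metric which is Euclidean in these coordinates. Let $\mu$ be a 1-form equal to $q(x\,dy+y\,dx)$ close to each saddle, equal to $\lambda_0$ outside small neighborhoods of the saddles, and a convex combination of the two in between. It has the same zeros as $\lambda_0$, and $|\lambda_0-\mu|\le(1-c)|\mu|$ for some $c>0$.

Let $R_\vartheta$ denote rotation of covectors through the angle $\vartheta$, in the sense for which $-\nu\wedge R_{\pi/2}\nu\ge0$. Put $\lambda^\vartheta=\lambda_0-\mu+R_\vartheta\mu$. Identifying 2-forms with functions, we have
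$$-\lambda^\vartheta\wedge\bdry_\vartheta\lambda^\vartheta\ge c|\mu|^2 .$$
Near a saddle $R_\vartheta\mu$ is closed, so at the saddle $\lambda^\vartheta=0$ and $d\lambda^\vartheta=d\lambda_0>0$.

Let $\Theta$ be a smooth function equal to $0$ on $(-\infty,-1]$ and to $2\pi$ on $[1,\infty)$, with $\Theta'>0$ in between. Replace $\lambda_z$ by $\lambda_z-\mu+R_\vartheta\mu$, where $\vartheta=\Theta(z/\epsilon)$. For $|z|\le\epsilon$, the left side of (\ref{ContactEq}) becomes at least
$$g+\epsilon^{-1}\Theta'\big(c|\mu|^2-O(\epsilon)|\mu|\big)-O(\epsilon)\ \ge\ g+\frac{c}{2\epsilon}\,\Theta'|\mu|^2-O(\epsilon),$$
where $g=d\lambda^\vartheta-\lambda^\vartheta\wedge(\bdry_z\lambda_z)|_{z=0}$. As functions of the point of $S$ and of $z/\epsilon\in[-1,1]$, neither $g$ nor $\Theta'|\mu|^2$ depends on $\epsilon$. Where $\Theta'=0$ we have $g>0$ by (\ref{ContactEq}), and where $\mu=0$ we have $g=d\lambda_0>0$. By compactness the expression is positive for small $\epsilon$. Finally, choose $\Theta(0)=\pi$.
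\end{proof}

\begin{proof}[Proof of Proposition \ref{TransverseProp}]
Shrink the periodic tube, extending $S$ across the region gained. Then Lemma \ref{FoliationLemma} gives a foliation $\cal F$ of $E$, and $\bdry E$ has a collar filled by closed orbits. On each boundary torus, $\bdry S$ is transverse to the orbits and has intersection number $+1$ with the meridian. It is therefore a single curve, homologous to a level of $nz+\theta$ for some $n\ge1$, and has slope $-1/n$. Sliding $S$ along the orbits in the collar, we make this curve the one given by Lemma \ref{SlopeLemma}. By Fact \ref{TautFact}, no component of $S$ is a disc.

By the same fact applied to $DE$, there is a tight positive contact structure $\xi$ on $E$ close to $\cal F$. It is transverse to $Y$, and along $\bdry S$ its slope exceeds that of $\bdry S$. Apply Lemmas \ref{EliminationLemma} and \ref{RotationLemma}. Along $\bdry S$, the new contact structure has slope less than that of $\bdry S$. So the holonomy $h:\reals\to\reals$ of its characteristic foliation around the meridian has translation number at most $-1/n$. In particular $h(z)<z$ for all $z$.

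Such an $h$ is also the holonomy of a foliation of everywhere negative slope. Hence, after a change of the coordinate $z$ on a neighborhood of the solid torus $\{r\le1\}$, the contact structure near $r=1$ has the form $\ker(dz+f\,d\theta)$ with $f>0$. The contact condition is $\bdry_rf>0$. Extend $f$ inward with $\bdry_rf>0$, so that it is a constant multiple of $r^2$ near the core. This extends the contact structure over $N$, transversely to $Y$.
\end{proof}

\section{Flattening a contact structure}\label{Flattening}

The next lemma uses the cylinder charts of \cite{OS1}. It is a variant of the construction there which introduces integral discs meeting every leaf of a transverse 1-foliation.

\begin{lemma}\label{FlatteningLemma}
Let $Q_0=F_0\times[-1,1]$ be a box system for $X$, and let $\eta>0$. There is a generic box system $Q\subset\intr Q_0$ such that every monotone modification $Y$ of $X$ in $Q$ is a modification in $Q_0$, with transit map within $\eta$ of that of $X$. If $X$ is transverse to a contact structure $\xi$, then $Q$ can be chosen so that every such $Y$ is transverse to a contact structure of the same sign.
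\end{lemma}

\begin{proof}
Identify $F_0$ with a Euclidean disc, and choose a compact $F'\subset\intr F_0$ such that every orbit meets $F'\times\{0\}$. For small $\kappa$, take a maximal $\kappa$-separated set of points $x_i\in F'$. Color these points with $m$ colors, $m$ independent of $\kappa$, so that points of the same color are at least $10\kappa$ apart. Assign to the colors disjoint horizontal slabs in the interior of $Q_0$. In the slab of its color, place over each $x_i$ a box of radius $2\kappa$, and perturb the boxes to be generic. Every orbit meets the interior of one of them. An orbit of $Y$ crosses at most one box in each slab, so it crosses $Q_0$ and is displaced by at most $5m\kappa$. This proves the first assertion.

Given $\xi$, we choose the levels of the boxes differently. Over the disc of radius $4\kappa$ about $x_i$, use the discs formed by the Legendrian lifts of the rays from $x_i$. For small $\kappa$, an interval of these discs lies in the given slab. They define disjoint charts in which $X$ is parallel to $\bdry_z$ and $\xi=\ker(dz+f\,d\theta)$. For $r>0$, both $f$ and $\bdry_rf$ have the sign of $\xi$. Take the boxes to be small perturbations of $\{r\le2\kappa,\ |z|\le\delta\}$, with levels $z=\text{const}$.

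Let $\chi(r)$ and $b(z)$ be cutoffs with values in $[0,1]$, with $\chi$ nonincreasing, whose product is supported in the chart and equals $1$ on the box. For $0\le s<1$, the forms
$$dz+(1-s\chi b)f\,d\theta$$
define, together with $\xi$ outside the charts, a contact structure of the same sign transverse to $X$. On the boxes it converges to the tangent planes of the levels as $s\to1$. So it is transverse to a given $Y$ when $s$ is close to $1$.
\end{proof}

\section{Smoothing a minimal flow}\label{Smoothing}

We say that a flow {\it fills} a generic box system if every orbit meets every sector. By compactness, every orbit segment of some fixed length then meets a fixed compact subset of the interior of each sector. So the property persists under modifications which change the transit map by a sufficiently $C^0$-small amount.

\begin{proposition}\label{SmoothingProp}
Suppose $M$ admits a continuous minimal flow $\phi$ and is not a torus bundle. Then $M$ has a smooth exact flow $X_0$ which fills a generic box system $Q_0$ consisting of one box.
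\end{proposition}

\begin{proof}
{\bf Step 1. General position.}
The flow $\phi$ has no fixed point and no closed orbit. By Whitney \cite{Wh} it has a local cross-section homeomorphic to an open disc. We first find a closed disc $F_0$ in this section such that a thin flow box $Q_0$ over it is generic in the topological sense: there are finitely many chords, at each of them the two curves cross, and no vertical segment of the side contains two ends of chords.

Take any closed disc, and a smaller closed disc $F'$ inside it. Only orbit segments which miss $F'$ are relevant, and by minimality they have bounded duration. Cover the boundary of the larger disc by finitely many discs, so small that none has a neighborhood joined to itself by such a segment. Perturb their boundary circles one at a time, enlarging $F'$ slightly at each stage so that only a compact family of the segments is involved. Near the circle being perturbed, the earlier circles and their images along these segments form a finite graph. This graph is tame, by the Schoenflies theorem. So we can make the circle cross it finitely often, away from its vertices. Let $F_0$ be the union of all the discs, with any holes filled in.

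\medskip\noindent
{\bf Step 2. Smooth models.}
As in Section \ref{Boxes}, $W=M-\intr Q_0$ is a union of compact orbit segments. Near each of them the images of $\bdry F_0$ form at most two crossing arcs, which can be straightened. Thus the space of segments has the local models of a branched surface. Working first over the double points, then over the arcs and circles of the branch locus, and then over the sectors, we identify $W$ with the fibered neighborhood of a smooth branched surface, by a homeomorphism taking orbit segments to fibers.

In these terms, the transit map of $\phi$ is a homeomorphism $\psi$ between two smooth discs, which on their boundaries is the diffeomorphism given by the fibers. It can be approximated uniformly by diffeomorphisms $\psi'$ with the same boundary values, see \cite{Mo}. Replacing $Q_0$ by the mapping cylinder of $\psi'$ gives a smooth flow with a generic box, having the same sectors. The underlying manifold is homeomorphic to $M$, by the Alexander trick, and hence diffeomorphic to it.

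Since $\phi$ is minimal, the compactness argument above gives $\eta>0$ such that any flow with transit map within $2\eta$ of $\psi$ fills $Q_0$.

\medskip\noindent
{\bf Step 3. Homology.}
Let $D$ be an open round disc of diameter less than $\eta$, with closure in the open top of $Q_0$. A {\it loop} will mean a $\phi$-orbit segment from $D$ to $D$, closed up inside $D$. The loops generate $\pi_1(M)$. Indeed, joining each point of $M$ to $D$ along its orbit gives a continuous section of the covering which corresponds to the subgroup they generate.

Suppose a nonzero $u\in H^1(M;\reals)$ is nonnegative on all loops. It is positive on some loop, and has the same value on the loops given by all nearby segments. Every orbit runs along such a segment with bounded gaps. Cutting long orbits at their visits to $D$, we see that $u$ is positive on all asymptotic cycles. By Schwartzman's theorem \cite{Sc}, $\phi$ then has a global cross-section, which we may take to be connected. This is a closed orientable surface whose return map has no periodic point, so by the Lefschetz formula it is a torus. This contradicts our hypothesis.

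There is therefore no such $u$. It follows that finitely many loops span $H_1(M;\reals)$ with nonnegative coefficients. Choose $\psi'$ within $\eta$ of $\psi$, and so close to it that the smooth flow $X$ has loops in the same classes and that every orbit of $X$ meets $D$.

\medskip\noindent
{\bf Step 4. An exact flow.}
Let $Q'\subset\intr Q_0$ be a flow box for $X$ lying under $\overline D$. Every point of $M$ lies on an $X$-orbit segment which starts and ends in $\intr Q'$ and can be closed up by an arc climbing through $\intr Q'$. Consider the forms $\omega_p$ of Section \ref{Boxes} for the resulting curves $p$. By compactness, a finite sum of them vanishes nowhere. By Step 3, we can add further nonnegative multiples of such forms to make the sum exact. Its kernel $X_0$ is a modification of $X$ in $Q'$. The transit map of $X_0$ in $Q_0$ is within $2\eta$ of $\psi$, so $X_0$ fills $Q_0$.
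\end{proof}

\section{Proof of the Asphericity Theorem}\label{Proofs}

\begin{proof}[Proof of Theorem \ref{TrichotomyThm}]
Suppose $M$ is not a torus bundle, and take $X_0$ and $Q_0$ from Proposition \ref{SmoothingProp}. Each time we apply Lemma \ref{FlatteningLemma}, we take $\eta$ so small that the modified flows still fill $Q_0$.

Suppose first that some modification of $X_0$ which fills $Q_0$ is the Reeb flow of a contact form of either sign. Every orbit meets $\intr Q_0$. So, by the usual transversality argument, multiplying the form by a generic function which is $C^\infty$-close to $1$, and equal to $1$ outside a large compact subset of $\intr Q_0$, makes it nondegenerate. The new Reeb flow still fills $Q_0$, and Corollary \ref{KnottedCor} gives (2).

Suppose now that there is no such Reeb flow. Apply Proposition \ref{AlternativeProp} to $X_0$ and a box system from Lemma \ref{FlatteningLemma}. We get an exact flow $X_1$ which fills $Q_0$ and has a negative partial section. The link of this section meets every sector of $Q_0$, as every orbit does. By Proposition \ref{TransverseProp}, $X_1$ is transverse to a negative contact structure.

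Apply Lemma \ref{FlatteningLemma} to $X_1$ and this contact structure, and then apply Proposition \ref{AlternativeProp} with the orientation of $M$ reversed. We get an exact flow $X_2$ which fills $Q_0$, is transverse to a negative contact structure, and has a positive partial section. By Proposition \ref{TransverseProp} it is also transverse to a positive contact structure. This is (3).
\end{proof}

To finish we need two known results, both proved with holomorphic curves.

\begin{fact}\label{UnknotFact}
Every nondegenerate contact form on $S^3$ {\rm\cite{HWZ}}, or on a closed oriented 3-manifold with $\pi_2\ne0$ {\rm\cite[Theorem 1.2]{CW}}, has a closed Reeb orbit which is an unknot.
\end{fact}

\begin{fact}\label{FillingFact}
Let $(V,\Omega)$ be a compact symplectic 4-manifold with $\Omega$ exact. Suppose $\bdry V$, which may be disconnected, has a positive contact structure on whose planes $\Omega$ is nondegenerate. Then this contact structure is tight, and every 2-sphere embedded in $\bdry V$ is null-homotopic in $V$ {\rm(Gromov and Eliashberg \cite{E1}; see also \cite{ET,GNW})}.
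\end{fact}

\begin{proof}[Proof of Theorem \ref{AsphericityThm}]
A minimal flow lifts to a minimal flow on any connected finite regular cover. Indeed, the deck translates of one minimal set are closed, are equal or disjoint, and cover the manifold. If $M$ is not aspherical, then $\pi_1(M)$ is finite or $\pi_2(M)\ne0$. In the first case we pass to the universal cover, which is $S^3$ by Perelman's theorem \cite{MT}. In the second we pass, if necessary, to the orientation cover. So it suffices to get a contradiction when $M$ is $S^3$, or is oriented with $\pi_2(M)\ne0$.

Such a manifold is not a torus bundle, and Fact \ref{UnknotFact} excludes case (2) of Theorem \ref{TrichotomyThm}. So there is an exact form $\omega$ whose kernel $X$ is transverse to a positive contact structure $\xi_+$ and to a negative one $\xi_-$. Following \cite{ET}, choose a 1-form $\lambda$ with $\lambda(X)>0$, and put $\Omega=\omega+\epsilon\,d(s\lambda)$ on $V=[-1,1]\times M$, where $s$ is the first coordinate. For small $\epsilon$, the hypotheses of Fact \ref{FillingFact} hold with $\xi_\pm$ on $\{\pm1\}\times M$.

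If $\pi_2(M)\ne0$, the sphere theorem gives an embedded sphere in $\{1\}\times M$ which is essential in $V$, a contradiction. If $M=S^3$, then $\xi_+$ and $\xi_-$ are both tight. By \cite{E2} they are isotopic to the plane fields orthogonal to the positive and negative Hopf fibrations. The Hopf invariants of these fields differ by one, so they are not homotopic. But $\xi_+$ and $\xi_-$ are homotopic, being transverse to the same vector field.
\end{proof}

None of the manifolds in Corollary \ref{GottschalkCor} is aspherical, so the corollary follows.

\end{document}
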